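\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\numberwithin{prop}{section}
\numberwithin{equation}{section}
\newtheorem*{definition*}{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Rm}{\mathsf{R}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}

\title{Flexible stability of quaternionic and octonionic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every lattice in $\mathrm{Sp}(n,1)$, $n\ge 3$, or in $\mathrm{F}_4^{-20}$ is flexibly stable in permutations, with a linear rate if it is cocompact. This gives flexibly stable groups that are infinite, hyperbolic, residually finite and have property (T). The proof also applies to the rank two groups $\mathrm{SU}(n,2)$, $n \ge 3$. Its main step is a Hartogs-type theorem, which completes a locally symmetric manifold with sufficiently mean concave boundary to a finite cover.
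\end{abstract}

\maketitle

\section{Introduction}

A group is stable in permutations if permutations that nearly satisfy its relations are always near permutations that satisfy them exactly. Lazarovich, Levit and Minsky \cite{LLM} proved a flexible form of this property for the fundamental groups of closed orientable hyperbolic surfaces, by cutting and repairing branched covers. The question that motivated the notion, raised by Becker and Lubotzky \cite{BL} and emphasized in \cite{LLM}, is which groups with Kazhdan's property (T) are flexibly stable. We answer it for all Kazhdan lattices of real rank one, except those in $\mathrm{Sp}(2,1)$.

\subsection*{Flexible stability}
For two permutations of a finite set, let $\mathrm{d}$ denote the proportion of points at which they differ. Let $\Gamma=\langle\Sigma\mid\mathcal{R}\rangle$ be a finitely presented group and $F_\Sigma$ the free group on $\Sigma$. The \emph{defect} of a homomorphism $\rho:F_\Sigma\to\Sym(\Omega)$ is $\max_{r\in\mathcal{R}}\mathrm{d}(\rho(r),\mathrm{id})$. We say that $\rho$ is \emph{$\varepsilon$-close to an action} if there are a set $\Omega'\supset\Omega$ with $|\Omega'|\le(1+\varepsilon)|\Omega|$ and a homomorphism $\rho':\Gamma\to\Sym(\Omega')$ with $\mathrm{d}(\rho(\sigma),\rho'(\sigma))\le\varepsilon$ for all $\sigma\in\Sigma$. Here $\rho(\sigma)$ fixes the new points.

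\begin{definition*}
The group $\Gamma$ is \emph{flexibly stable in permutations} if for each $\varepsilon>0$ there is $\delta>0$ such that every $\rho$ of defect at most $\delta$, on any finite set, is $\varepsilon$-close to an action. The rate is \emph{linear} if one can take $\delta=\varepsilon/C$ for a constant $C$.
\end{definition*}

\begin{theorem}\label{thm:main}
Let $G$ be one of the groups
$$\mathrm{Sp}(n,1)\ \ (n\ge3),\qquad \mathrm{F}_4^{-20},\qquad \mathrm{SU}(n,2)\ \ (n\ge 3).$$
Every lattice in $G$ is flexibly stable in permutations. For cocompact lattices the rate is linear.

The same holds for every connected linear simple Lie group $G$ whose symmetric space is quaternion-K\"ahler, of noncompact type and of dimension at least $12$.
\end{theorem}

The lattices may have torsion. All of them are residually finite and have property (T), so by \cite{BL} the added points cannot be dispensed with. The cocompact rank one case gives the following.

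\begin{cor}
There are infinite residually finite hyperbolic groups with property (T) that are flexibly stable in permutations. They include the fundamental groups of all closed octonionic hyperbolic manifolds of dimension $16$, and of all closed quaternionic hyperbolic manifolds of dimension at least $12$.
\end{cor}

To our knowledge flexible stability was not known for any infinite residually finite hyperbolic Kazhdan group, for the fundamental group of any closed negatively curved manifold of dimension above two, or for any lattice in a simple Lie group of rank two.

\subsection*{On the method}
Scale the symmetric space $X$ of $G$ so that its Ricci curvature is $-1$, and suppose for now that $M=\Gamma\backslash X$ is a manifold. An almost-action of $\Gamma$ gives an incomplete manifold $P$ with a local isometry to $M$, in which few points are near the missing part. As in \cite{LLM}, we first cut $P$ so that its boundary has a good shape, and then cap off the result. For surfaces the good shape is convex. Here it is mean concave, and the capping theorem reads as follows. Mean curvature is the divergence of the outward unit normal, so it is positive for a ball and negative for the complement of a ball.

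\begin{theorem}\label{thm:cap intro}
Let $G$ be as in Theorem \ref{thm:main}, let $\Gamma$ be a torsion-free lattice in $G$, and let $P\to M=\Gamma\backslash X$ be a local isometry. Let $Z\subset P$ be a compact smooth domain such that every geodesic starting in $Z$ extends in $P$ to length greater than $1$. If $\partial Z$ has mean curvature less than $-2$, then $Z$ embeds over $M$ in a finite cover $Q$ of $M$ with
$$\Vol(Q\setminus Z)\le\tfrac12\Area(\partial Z).$$
\end{theorem}

The obstruction to such an embedding is branching in codimension two. The tube of radius $r$ about a minimal submanifold of codimension two has mean curvature at most $r+1/r$, which equals $2$ at $r=1$. One may therefore hope that branching can be pushed away from a boundary that is more concave than this. We prove a version of this statement, without ever locating a branch set, by applying Morse theory to pairs and triples of overlapping balls (Theorem \ref{thm:thicken}). This makes room for the domain to grow, and we enlarge it by minimizing perimeter plus a multiple of volume. The two steps alternate. The process could only get stuck at a stable hypersurface of small constant mean curvature, and a Bochner-type identity excludes these (Proposition \ref{prop:curvature}). The same identity gives the initial cut (Theorem \ref{thm:cut}).

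The proof works for any symmetric space of noncompact type with Ricci curvature $-1$ that satisfies Proposition \ref{prop:curvature}. Our estimate falls short of that proposition for $\mathrm{Sp}(2,1)$, and we leave this case open.

\subsection*{Related works}
Much of the interest in flexible stability came from its link with soficity \cite{BB}. Non-sofic groups, even hyperbolic ones, are now known to exist; see \cite{ST} and the references there. Thom \cite{Thom} recently proved that $\mathrm{SL}_d(\ZZ)$, $d\ge6$, and $\mathrm{Sp}_{2g}(\ZZ)$, $g\ge5$, are flexibly stable. His argument uses bounded generation, the Stuck--Zimmer theorem, and root subgroups that are central in Kazhdan subgroups. None of these is available in a non-elementary hyperbolic group.

The closest geometric result is due to Fr\k{a}czyk and Lowe \cite{FL}. They show that a branched cover of a closed octonionic hyperbolic manifold is close to a genuine cover if its branch locus has small volume \emph{in the base}. This is cosystolic expansion for the discrete metric on the coefficient group. Flexible stability concerns the Hamming metric, see \cite{CL}. The branch locus is then sparse only \emph{in the cover}, and its image in the base may have arbitrarily large volume.

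Several tools are borrowed. The minimizers of Section \ref{sec:minimizers} are variants of Gromov's $\mu$-bubbles, and the smoothing of weakly mean convex sets is in the spirit of \cite{Gromov}. Lemma \ref{lem:piece} adapts Kun's decomposition into expanders \cite{Kun}. The identity behind Proposition \ref{prop:curvature} is the classical Yano-type divergence computation for the structure vector fields of a real hypersurface. It is a relative of Corlette's Bochner formula \cite{Corlette}.

\section{Partial covers and geometric stability}\label{sec:partial}

Fix $G$ as in Theorem \ref{thm:main}. Its symmetric space $X$ has dimension $d$, non-positive sectional curvature, and Ricci curvature $-1$. Let $\Gamma$ be a lattice in $G$; it is finitely presented. Choose a torsion-free normal subgroup $\Gamma_0$ of finite index. The finite group $\Phi=\Gamma/\Gamma_0$ acts on the manifold $M=\Gamma_0\backslash X$.

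\subsection*{Partial covers}

\begin{definition*}
A \emph{partial cover} is a Riemannian $d$-manifold $P$ without boundary, with an isometric action of $\Phi$ and an equivariant local isometry $p:P\to M$. It need not be connected or complete. It is a \emph{finite cover} if $p$ is a covering map of finite degree, possibly zero.
\end{definition*}

Embeddings of partial covers are understood to be equivariant and to commute with the maps to $M$. A subset is \emph{invariant} if it is $\Phi$-invariant. The pullback $\widetilde P=P\times_MX$ has an action of $\Gamma$ and an equivariant local isometry to $X$, again denoted $p$. Conversely, any such manifold over $X$ gives a partial cover after dividing by $\Gamma_0$.

The \emph{depth} $\dep(y)\in(0,\infty]$ of $y\in P$ is the supremum of the $r$ such that $\exp_y$ is defined on the ball of radius $r$. On an incomplete component it is the distance to the boundary of the metric completion. So it is $1$-Lipschitz there, and its level sets have measure zero. Put $P_t=\{\dep\ge t\}$. We call $P$ \emph{bounded} if it has finite volume and $P_t$ is compact for all $t>0$. The open $r$-neighborhood of a set $Y$ is denoted $N_r(Y)$.

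Here is the geometric form of the main result. Its constants do not depend on the lattice.

\begin{theorem}\label{thm:geometric}
There are constants $R, C \ge 1$ depending only on $X$ with the following property. For every bounded partial cover $P$ there are an invariant compact set $Y\subset P$ and an embedding of $N_1(Y)$ in a finite cover $Q$ such that
$$\Vol(P\setminus Y)+\Vol(Q\setminus Y)\le C\Vol(P\setminus P_R).$$
\end{theorem}

\subsection*{From geometric to algebraic stability}

\begin{prop}\label{prop:algebraic}
Theorem \ref{thm:geometric} implies Theorem \ref{thm:main}.
\end{prop}

\begin{proof}
Let $\Gamma=\langle\Sigma\mid\mathcal R\rangle$, and let $\rho:F_\Sigma\to\Sym(\Omega)$ have defect $\delta$, with $|\Omega|=N$. Fix $o\in X$ and $D_0>\max_{\sigma\in\Sigma} \dist(o,\sigma o)$. Let $D\ge D_0+R$ be a parameter, and put $B=B(o,D)$. The constants implied by $O(\cdot)$ below do not depend on $D$ or $\rho$.

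The set $T=\{t\in\Gamma:tB\cap B\ne\emptyset\}$ is finite. Choose a word $w_t\in F_\Sigma$ for each $t\in T$, and write $\omega\cdot t=\rho(w_t)^{-1}\omega$. Let $\Omega_0$ consist of the $\omega\in\Omega$ satisfying
\begin{equation}\label{eq:local action}
\omega\cdot1=\omega,\qquad \omega\cdot\sigma=\rho(\sigma)^{-1}\omega,\qquad(\omega\cdot t)\cdot t'=\omega\cdot(tt')
\end{equation}
for all $\sigma\in\Sigma$ and whenever $t,t',tt'\in T$. These are finitely many consequences of the relations, so $|\Omega\setminus\Omega_0|\le C_D\delta N$ with $C_D$ independent of $\rho$.

For $\gamma\in\Gamma$ and $\omega\in\Omega_0$ take a copy $B_{\gamma,\omega}$ of $\gamma B$. Glue $B_{\gamma,\omega}$ to $B_{\gamma',\omega'}$ along $\gamma B\cap\gamma'B$ whenever this set is non-empty and $\omega'=\omega\cdot(\gamma^{-1}\gamma')$. By \eqref{eq:local action} this is an equivalence relation over each point of $X$. Two charts are either disjoint or glued along their whole overlap, so the result $\widetilde P$ is Hausdorff. The group $\Gamma$ acts on it by translating the charts. Let $P=\Gamma_0\backslash\widetilde P$. It is covered by finitely many charts, so it is totally bounded. Hence the complete subsets $P_t$ are compact.

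Suppose that $x\in\gamma_0B$. By \eqref{eq:local action}, sending the point of $B_{\gamma,\omega}$ over $x$ to $\omega\cdot(\gamma^{-1}\gamma_0)$ defines an injection of the fiber over $x$ into $\Omega$. Thus $\Vol(P)\le N\Vol(M)$, and $P$ is bounded. Let $M_D$ be the image of $\Gamma B(o,D-R)$ in $M$. Over each point of $M_D$ lie at least $|\Omega_0|$ points of $P_R$. Therefore
$$(1-\theta)N\Vol(M)\le \Vol(P_R)\le\Vol(P)\le N\Vol(M),$$
where $\theta=C_D\delta+\Vol(M\setminus M_D)/\Vol(M)$.

Take $Y$ and $Q$ from Theorem \ref{thm:geometric}. The cover $\widetilde Q\to X$ is trivial, and $\Gamma$ acts on its set of sheets $\Omega'$. Comparing volumes gives $|\Omega'|=N+O(\theta N)$.

Call $\omega\in\Omega_0$ \emph{good} if the part of $B_{1,\omega}$ over $B(o,D_0)$ lies in the preimage of $N_1(Y)$. If $\omega$ is not good, then $B_{1,\omega}$ contains a unit ball that lies over $B(o,D_0+1)$ and misses the preimage of $Y$. These balls are disjoint, and their union maps to $P\setminus Y$ with multiplicity $O(1)$. So all but $O(\theta N)$ points of $\Omega$ are good.

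A good $\omega$ determines the sheet $j(\omega)\in\Omega'$ that contains this part of $B_{1,\omega}$, and $j$ is injective. Suppose that $\omega$ and $\omega\cdot\sigma$ are both good. The charts $B_{1,\omega}$ and $B_{\sigma,\omega\cdot\sigma}=\sigma B_{1,\omega\cdot\sigma}$ share their point over $\sigma o$. Hence
$$j(\rho(\sigma)^{-1}\omega)=\sigma^{-1}j(\omega).$$
Add fixed points to $\Omega'$ if necessary so that $|\Omega'|\ge N$, and extend $j$ to an injection of $\Omega$. This shows that $\rho$ is $O(\theta)$-close to an action.

Since $M$ has finite volume, $\theta$ is as small as we like if first $D$ is large and then $\delta$ is small. If $M$ is compact, we fix $D$ with $M_D=M$ and obtain a linear rate.
\end{proof}

In the rest of the paper $C$ denotes constants that depend only on $X$. They may change from line to line.

\section{Concave sets and minimizing hypersurfaces}\label{sec:minimizers}

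For a hypersurface with unit normal $\nu$ we write $S=\nabla\nu$ and $H=\tr S$. On the boundary of a domain, $\nu$ points outward. The next proposition is the only place where the quaternionic or octonionic structure is used.

\begin{prop}\label{prop:curvature}
There are constants $c_0>2$ and $\lambda,b>0$ such that every smooth two-sided hypersurface in a manifold locally isometric to $X$ carries a smooth tangent vector field $\beta$ with $|\beta|\le b|S|$ and
$$|S|^2-1\ge2\lambda+\Div\beta\qquad\text{wherever }|H|\le c_0.$$
\end{prop}

\emph{Proposition \ref{prop:curvature} and Lemma \ref{lem:smoothing} below are proved in Appendix \ref{sec:appendix}.}

\subsection*{Sets of finite perimeter}
We refer to \cite{Maggi} for the basic theory. All sets considered are relatively compact in a partial cover. We write $\Per(Y;A)$ for the perimeter of $Y$ inside $A$. Recall the inequalities
\begin{align}
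\Per(A\cup B)+\Per(A\cap B)&\le\Per(A)+\Per(B),\label{eq:submodular}\\
\Per(A\cap B)+\Per(A\setminus B)&\le\Per(A)+2\Per(B).\label{eq:split}
\end{align}
If $\varphi$ is $1$-Lipschitz, then the coarea formula gives, for almost every $s$,
\begin{equation}\label{eq:slice}
\Per(Y\cap\{\varphi>s\})\le\Per(Y;\{\varphi>s\})+\tfrac{d}{ds}\Vol(Y\cap\{\varphi<s\}).
\end{equation}

We shall minimize functionals of the form
\begin{equation}\label{eq:functional}
\Per(Y)+\int_Y\mu+\Psi(\Vol(Y))
\end{equation}
among sets with $Z\subset Y\subset O$. Here $\mu$ and $\Psi$ are smooth, $O$ is compact with boundary of measure zero, and $Z$ is a compact smooth domain, possibly empty. Minimizers exist by compactness. Away from $Z\cup\partial O$ they are almost minimizers of perimeter. Their boundary there is a smooth hypersurface outside a closed set of Hausdorff dimension at most $d-8$, and its area in small balls of radius $r$ is $O(r^{d-1})$; see \cite[Part III]{Maggi} and, for the Riemannian setting, \cite{Morgan}. Changing a minimizer by a null set, we always take it to be \emph{reduced}, meaning that it is the support of its own volume measure. The main example is
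$$E_c(Y)=\Per(Y)+c\Vol(Y).$$
By \eqref{eq:submodular}, the union of two minimizers of $E_c$ is a minimizer. So there is a largest minimizer, and it is invariant if $Z$ and $O$ are.

\subsection*{Concave sets}

\begin{definition*}
A compact set $Y$ in a partial cover is \emph{$c$-concave at $y\in Y$} if
$$\Div\big(\nabla\varphi/|\nabla\varphi|\big)(y)\le-c$$
for every smooth function $\varphi$ near $y$ such that $\nabla\varphi(y)\ne0$ and $\varphi|_Y$ has a local maximum at $y$. It is \emph{$c$-concave} if this holds at all of its points.
\end{definition*}

A compact smooth domain with $H\le-c$ is $c$-concave. In the definition we may assume that the maximum is strict, by subtracting $\dist(\cdot,y)^4$ from $\varphi$. It follows that the closure of a union of $c$-concave sets is $c$-concave, provided it is compact. Indeed, a strict local maximum on the closure is a limit of local maxima on members of the union.

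\begin{lemma}\label{lem:smoothing}
Let $Y$ be an invariant $c$-concave set, and let $0<c'<c$. Every neighborhood of $Y$ contains an invariant compact smooth domain $Z\supset Y$ with $H<-c'$.
\end{lemma}

\begin{lemma}\label{lem:barrier}
Let $Y$ be a reduced compact set of finite perimeter.
\begin{enumerate}
\item If $y\in Y$ has a neighborhood $U$ such that removing subsets of $U$ from $Y$ never decreases $E_c$, then $Y$ is $c$-concave at $y$.
\item If $Y$ minimizes $E_c$ among sets between $Z$ and $O$, where $Z$ lies in the interior of $O$ and has $H<-c$, then $Z$ lies in the interior of $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $\varphi|_Y$ has a strict local maximum at $y$, and that $V=\nabla\varphi/|\nabla\varphi|$ has $\Div V>-c$ near $y$. For generic $s$ slightly below $\varphi(y)$, let $A$ be the part of $Y\cap\{\varphi>s\}$ near $y$. It has positive volume. The divergence theorem gives $\int_A\Div V\le\Per(Y)-\Per(Y\setminus A)$. So $E_c(Y\setminus A)<E_c(Y)$, a contradiction.

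(2) The field $V=\nabla\dist(\cdot,Z)$ has $\Div V<-c$ just outside $Z$. For small generic $s$ let $A=N_s(Z)\setminus Y$. The divergence theorem gives $\int_A\Div V\ge\Per(Y\cup A)-\Per(Y)$. So $E_c(Y\cup A)<E_c(Y)$ unless $A$ is null.
\end{proof}

\subsection*{An estimate for the perimeter of minimizers}
The perimeter of a minimizer is controlled by its volume near the outer obstacle. Write $d_O=\dist(\cdot,P\setminus O)$.

\begin{prop}\label{prop:perimeter}
Let $Y$ minimize \eqref{eq:functional} among sets between $Z$ and $O$. Assume that $Z$ lies in the interior of $Y$, that $d_O\ge\eta>0$ on $Z$, and that
$$\sup|\mu|+\sup|\Psi'|\le c_0,\qquad\sup|\nabla\mu|+|\Psi''(\Vol(Y))|\Per(Y)\le\lambda.$$
Then $\Per(Y)\le C_\eta\Vol(Y\cap\{d_O<\eta\})$, where $C_\eta$ depends only on $X$ and $\eta$.
\end{prop}

\begin{proof}
Let $\Lambda$ be the regular part of $\partial Y$ in the interior of $O$. The first variation gives $H=-\mu-\Psi'(\Vol(Y))$ on $\Lambda$, so $|H|\le c_0$. For a normal variation with compactly supported speed $f$, the second variation is
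$$\int_\Lambda\Big(|\nabla f|^2-(|S|^2-1)f^2+(\partial_\nu\mu)f^2\Big)+\Psi''(\Vol(Y))\Big(\int_\Lambda f\Big)^2\ge0.$$
By the Cauchy--Schwarz inequality and our assumption,
\begin{equation}\label{eq:stability}
\int_\Lambda(|S|^2-1)f^2\le\int_\Lambda|\nabla f|^2+\lambda\int_\Lambda f^2.
\end{equation}
Insert Proposition \ref{prop:curvature} and integrate by parts. For every $\epsilon>0$ this gives
$$\lambda\int f^2\le\int|\nabla f|^2+2b\int|S||f||\nabla f|\le\Big(1+\frac{b^2}{\epsilon}\Big)\int|\nabla f|^2+\epsilon\int|S|^2f^2.$$
Take $\epsilon=\lambda/(2+2\lambda)$ and bound the last integral by \eqref{eq:stability}. We obtain
\begin{equation}\label{eq:poincare}
\int_\Lambda f^2\le C\int_\Lambda|\nabla f|^2.
\end{equation}
By the dimension and area bounds recalled above, the singular set has zero capacity in $\partial Y$. So \eqref{eq:poincare} holds for every Lipschitz $f$ with compact support in the interior of $O$. Take a function of $d_O$ that vanishes for $d_O\le\eta/4$ and equals $1$ for $d_O\ge\eta/2$. This gives $\Per(Y)\le C_\eta\Per(Y;\{d_O\le\eta/2\})$.

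For $\eta/2<s<\eta$ the set $Y\cap\{d_O>s\}$ is a competitor. By \eqref{eq:slice}, for almost every such $s$,
$$\Per(Y;\{d_O\le \eta/2\})\le\tfrac{d}{ds}\Vol(Y\cap\{d_O<s\})+c_0\Vol(Y\cap\{d_O<\eta\}).$$
Integrating over $s$ completes the proof.
\end{proof}

\section{Cutting along concave hypersurfaces}\label{sec:cut}

In this section we show that a bounded partial cover becomes concave after removing a set whose volume is comparable to that of its shallow part.

\begin{theorem}\label{thm:cut}
Let $c=(2+c_0)/2$. There is $R$ depending only on $X$ such that every bounded partial cover $P$ contains invariant compact sets $Z\subset Y\subset P_2$ with the following properties.
\begin{enumerate}
\item $Z$ is a smooth domain with $H<-c$.
\item $Y$ minimizes $E_c$ among sets between $Z$ and $P_2$.
\item $\Per(Y)+\Vol(P\setminus Y)\le C\Vol(P\setminus P_R)$.
\end{enumerate}
\end{theorem}

The main point is that every deep set with small ratio of perimeter to volume meets a concave set. Throughout the section $P$ is bounded. The sets in the next four lemmas need not be invariant.

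\subsection*{Sets of small perimeter}
Put $L=\min\{1/4,\lambda/(2c_0)\}$ and $R_0=3+2/L$.

\begin{lemma}\label{lem:chi}
For every set $T\subset P_{3R_0}$ of finite perimeter there is a smooth $\chi_T:P\to[0,1]$ that vanishes outside $N_{R_0}(T)$ and satisfies $|\nabla\chi_T|\le L$ and $\Vol\{\chi_T\ne1_T\}\le C\Per(T)$.
\end{lemma}

\begin{proof}
Let $u(y)$ be the proportion of vectors $v$ in the unit ball of the tangent space at $y$ for which $\exp_yv$ is defined and lies in $T$. This is a continuous function, and $T^\sharp=\{u\ge1/2\}$ lies in $N_1(T)$. By smoothing a function of the distance to $T^\sharp$, choose $\chi_T$ with $|\nabla\chi_T|\le L$ that equals $1$ on $T^\sharp$ and vanishes outside $N_{R_0-1}(T^\sharp)$.

For $y\in N_{R_0}(T)$ let
$$e(y)=\int_{|v|<R_0}|1_T(\exp_yv)-1_T(y)|\,dv.$$
Then $\int e\le C\Per(T)$. To see this, approximate $1_T$ by smooth functions, integrate the gradient along geodesics, and use the invariance of Liouville measure.

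If $\chi_T(y)\ne1_T(y)$, then either $y\in T\triangle T^\sharp$, or $y$ is within $R_0-1$ of a point where $u=1/2$. Regard $\exp_y$ as a local isometry from a ball of radius $R_0$ in $X$. In both cases this ball contains a unit ball on a definite fraction of which the pullback of $1_T$ differs from $1_T(y)$. So $e(y)\ge1/C$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:improve}
There is $C_1$ depending only on $X$ such that for each $\alpha>0$ and all $R\ge R(X,\alpha)$ the following holds. For every $T\subset P_{R-1}$ of finite perimeter there is a set $T'$ with
$$\Vol(T\triangle T')\le C_1\Per(T),\qquad\Per(T')\le\alpha\Per(T).$$
\end{lemma}

\begin{proof}
Let $\mu=c_0(1-2\chi_T)$, and let $T'$ minimize $\Per(Y)+\int_Y\mu$ among subsets of $P_1$. Comparison with $T$ gives
$$\Per(T)\ge\int_{T'}\mu-\int_T\mu\ge c_0\Vol(T\triangle T')-2c_0\Vol\{\chi_T\ne1_T\},$$
which proves the first inequality.

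Let $v(s)=\Vol(T'\cap\{\dep<s\})$ and $s_0=R-1-R_0$. We have $\mu=c_0$ on $\{\dep\le s_0\}$. Comparing $T'$ with $T'\cap\{\dep>s\}$ and using \eqref{eq:slice}, we get $c_0v(s)\le v'(s)$ for almost every $s<s_0$. Since $v$ is non-decreasing,
$$v(2)\le e^{-c_0(s_0-2)}v(s_0)\le e^{-c_0(s_0-2)}C_1\Per(T).$$
Proposition \ref{prop:perimeter} with $Z=\emptyset$ and $\eta=1$ gives $\Per(T')\le Cv(2)$. This is at most $\alpha\Per(T)$ when $R$ is large.
\end{proof}

\subsection*{Expanding pieces}
Put $h=1/(2C_1)$. A set $A$ of positive volume is an \emph{$\alpha$-piece} if $\Per(A)\le\alpha\Vol(A)$, while $\Per(A')\ge h\Vol(A')$ for every $A'\subset A$ with $\Vol(A')<\Vol(A)/3$.

\begin{lemma}\label{lem:piece}
Let $0<\alpha<h$, and let $R$ be large in terms of $X$ and $\alpha$. Every $B\subset P_{R-1}$ with $\Per(B)<\frac\alpha2\Vol(B)$ contains an $\alpha$-piece.
\end{lemma}

\begin{proof}
Call a set $T\subset B$ \emph{isolated} if it has positive volume and $\Per(T)\le h\Vol(T)$. The isoperimetric inequality in the compact set $P_1$ bounds the volumes of isolated sets away from zero.

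Start with $B_0=B$. If $B_{i-1}$ contains an isolated set, choose one, $T_i$, whose volume is at most twice the infimum over all such sets. Let $T_i'$ be given by Lemma \ref{lem:improve} with $\alpha/(8h)$ in place of $\alpha$. Put
$$A_i=B_{i-1}\cap T_i',\qquad B_i=B_{i-1}\setminus T_i'.$$
By the choice of $h$ we have $\frac12\Vol(T_i)\le\Vol(A_i)\le\frac32\Vol(T_i)$. So the process stops at some $B_m$, and $\sum\Vol(T_i)\le2\Vol(B)$. By \eqref{eq:split},
$$\Per(B_m)+\sum_i\Per(A_i)\le\Per(B)+2\sum_i\Per(T_i')<\alpha\Vol(B).$$
Thus one of the sets $A_1,\dots,A_m,B_m$, which partition $B$, has perimeter less than $\alpha$ times its volume. It is not $B_m$, since $B_m$ is not isolated. So it is some $A_i$. A subset of $A_i$ of volume less than $\Vol(A_i)/3\le\Vol(T_i)/2$ is not isolated, by the choice of $T_i$. Hence $A_i$ is an $\alpha$-piece.
\end{proof}

\begin{lemma}\label{lem:meets concave}
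There is $\alpha\in(0,h)$ depending only on $X$ such that every $\alpha$-piece $A\subset P_{3R_0}$ meets a $c_0$-concave subset of $P_4$.
\end{lemma}

\begin{proof}
First choose $\theta\in(0,1/4)$ and a smooth function $F$ on $\RR$ such that
$$F(w)=c_0w\ \text{ for }w\le\theta,\qquad F(w)\le-\theta\ \text{ for }w\ge\tfrac14,$$
and such that $|F'|\le c_0$ and $|wF''(w)|\le\lambda/(2c_0)$ everywhere. To do so, let $F'$ decrease slowly from $c_0$ to $-c_0$ as a fixed function of $\log(w/\theta)$, and then take $\theta$ small.

Let $V=\Vol(A)$. By Lemma \ref{lem:chi} and the coarea formula, there is a regular value $s\in(\frac13,\frac23)$ of $\chi_A$ such that $O=\{\chi_A\ge s\}\subset P_4$ has perimeter at most $C\alpha V$. As $L\le1/4$, both $O\triangle A$ and $O\cap\{d_O<1\}$ lie in $\{\chi_A\ne1_A\}$. So they have volume at most $C\alpha V$.

For $Y\subset O$ write $w(Y)=\Vol(O\setminus Y)/V$. Let $Y$ minimize $\Per(Y)-V F(w(Y))$ among subsets of $O$, and put $w=w(Y)$. This functional has the form \eqref{eq:functional} with $\mu=0$, $\Psi'=F'$ and $\Psi''=-F''/V$. If $\alpha$ is small, comparison with $O$ gives
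$$\Per(Y)<(\theta+F(w))V.$$
In particular $w<1/4$.

Suppose that $w\ge\theta$. Then $\Per(Y)\le2c_0wV$, so Proposition \ref{prop:perimeter} applies and gives $\Per(Y)\le C\alpha V$. The set $A\setminus Y$ then has perimeter at most $C\alpha V$, and its volume lies between $(\theta-C\alpha)V$ and $(\frac14+C\alpha)V$. For small $\alpha$ this contradicts the definition of a piece.

Hence $w<\theta$. On sets whose volume is close to that of $Y$, the functional therefore equals $E_{c_0}$ up to a constant. By Lemma \ref{lem:barrier}(1), $Y$ is $c_0$-concave. It meets $A$ because $\Vol(A\setminus Y)\le(\theta+C\alpha)V<V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cut}]
Take $\alpha$ from Lemma \ref{lem:meets concave}, and then $R>3R_0+1$ as in Lemma \ref{lem:piece}. Put $\delta=\Vol(P\setminus P_R)$.

Let $Y^*$ be the closure of the union of all $c_0$-concave subsets of $P_4$. It is invariant and $c_0$-concave. By Lemma \ref{lem:smoothing} there is an invariant smooth domain $Z$ with $Y^*\subset Z\subset P_3$ and $H<-c$. Let $Y$ be the largest minimizer of $E_c$ among sets between $Z$ and $P_2$. By Lemma \ref{lem:barrier}(2) and Proposition \ref{prop:perimeter} with $\eta=1$,
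$$\Per(Y)\le C\Vol(P\setminus P_3)\le C\delta.$$

By the coarea formula there is $t\in(R-1,R)$ with $\Per(P_t)\le\delta$. The set $B=P_t\setminus Y$ has $\Per(B)\le C\delta$. It misses $Y^*$, so by Lemma \ref{lem:meets concave} it contains no $\alpha$-piece. Lemma \ref{lem:piece} now gives $\Vol(B)\le2\Per(B)/\alpha$. Hence $\Vol(P\setminus Y)\le\Vol(B)+\delta\le C\delta$.
\end{proof}

\section{Thickening concave sets}\label{sec:thicken}

We now change the ambient partial cover so as to push its missing part away from a concave set. For $c>2$, fix $r_c>1$ with $r_c+1/r_c<c$.

\begin{theorem}\label{thm:thicken}
Let $c>2$, and let $Y$ be an invariant $c$-concave set in a partial cover $P$, with $\dep>1$ on $Y$. Then $N_1(Y)$ embeds in a partial cover in which every point of $Y$ has depth at least $r_c$.
\end{theorem}

By Lemma \ref{lem:smoothing}, $Y$ lies in an invariant compact smooth domain on which $\dep>1$ and whose boundary satisfies
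\begin{equation}\label{eq:H bound}
H+r+1/r<0\qquad\text{for all }r\in[1,r_c].
\end{equation}
In this section $Z$ denotes the preimage of this domain in $\widetilde P$. The map $p:Z\to X$ is proper and $\Gamma$-equivariant, and $Z$ is compact modulo $\Gamma$. For $y\in Z$, let $B_r(y)\subset X$ be the open ball of radius $r$ about $p(y)$.

\subsection*{Gluing balls}
Let $D_r$ be the set of pairs $(y,y')\in Z\times Z$ with $\dist(p(y),p(y'))<2r$, that is, with $B_r(y)\cap B_r(y')\neq\emptyset$.

\begin{definition*}
An \emph{$r$-gluing} is a symmetric $\Gamma$-invariant subset $\cG\subset D_r$ that contains the diagonal, is open and closed in $D_r$, and satisfies the following condition.
\begin{itemize}
\item[$(*)$] If $(y_1,y_2),(y_2,y_3)\in\cG$ and $B_r(y_1)\cap B_r(y_2)\cap B_r(y_3)\ne\emptyset$, then $(y_1,y_3)\in\cG$.
\end{itemize}
An $r'$-gluing $\cG'$ with $r'\ge r$ \emph{extends} $\cG$ if $\cG'\cap D_r=\cG$.
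\end{definition*}

Given an $r$-gluing, take a copy of $B_r(y)$ for each $y\in Z$, and glue the copies for $y$ and $y'$ along their whole overlap when $(y,y')\in\cG$. By $(*)$ this is an equivalence relation. The quotient $\widetilde P(\cG)$ is Hausdorff, since two charts that are not glued are disjoint. It is second countable, since $\cG$ is a neighborhood of the diagonal, so that the charts of a countable dense subset of $Z$ cover it. It carries an action of $\Gamma$ and an equivariant local isometry to $X$, and the center of each chart has depth at least $r$. If $\cG'$ extends $\cG$, then $\widetilde P(\cG)$ embeds in $\widetilde P(\cG')$.

Each $y\in Z$ lies on a unique continuous section $s_y:B_1(y)\to\widetilde P$ of $p$. Intersections of balls in $X$ are convex. So $s_y$ and $s_{y'}$ agree either everywhere or nowhere on their common domain, and which case occurs is locally constant on $D_1$. The pairs in $D_1$ for which they agree form a $1$-gluing $\cG_1$, with $\widetilde P(\cG_1)=N_1(Z)$. To prove Theorem \ref{thm:thicken} it therefore suffices to extend $\cG_1$ to an $r_c$-gluing.

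\subsection*{Second variation of distance}
Fix $r\in[1,r_c]$. Call $y\in Z$ a \emph{foot} of $x\in X$ if the function $\dist(x,p(\cdot))$ on $Z$ has a local minimum at $y$, with value $r$. In that case $y\in\partial Z$, and the geodesic from $p(y)$ to $x$ starts in the direction of the outward normal $\nu$. We identify the tangent spaces along this geodesic by parallel transport. Let $\Rm$ be the curvature tensor. The quadratic form
$$K(w)=-\langle\Rm(w,\nu)\nu,w\rangle$$
is non-negative, has trace $1$, and is parallel along the geodesic. Define a quadratic form on $\nu^\perp$ by
$$q_y(w)=\langle Sw,w\rangle+rK(w).$$

\begin{lemma}\label{lem:foot}
Let $y$ be a foot of $x$.
\begin{enumerate}
\item The form $q_y$ has negative trace on every hyperplane of $\nu^\perp$.
\item Let $y(t)$ be the geodesic of $\partial Z$ through $y$ with initial velocity $w$. Let $x(t)$ be a curve through $x$ with initial velocity $w$ and acceleration $z$. Then
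$$\dist\big(x(t),p(y(t))\big)\le r+\tfrac12t^2\big(q_y(w)+\langle z,\nu\rangle\big)+o(t^2).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Part (2) is the second variation formula for length, applied to the parallel field $w$. For (1), let $e\perp\nu$ be a unit vector. Keep $x$ fixed, move $y$ along $\partial Z$ in the direction $e$, and use the variation field $(1-s/r)e$, $0\le s\le r$. As $y$ is a local minimum,
$$0\le\langle Se,e\rangle+\frac1r+\frac r3K(e)\le q_y(e)+\frac1r.$$
So the trace of $q_y$ on the orthogonal complement of $e$ in $\nu^\perp$ is $H+r-q_y(e)\le H+r+1/r$. This is negative by \eqref{eq:H bound}.
\end{proof}

\subsection*{Triples and pairs}
The next two lemmas show that, as the radius grows, new overlaps impose no new conditions on the gluing.

\begin{lemma}\label{lem:triples}
Suppose that the closures of $B_r(y_1),B_r(y_2),B_r(y_3)$ have a common point. Then there are points $y_i'\in Z$ arbitrarily close to $y_i$ such that the open balls $B_r(y_i')$ have a common point.
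\end{lemma}

\begin{proof}
Let $x$ lie in the three closures. If $y_i$ is not a foot of $x$, then after an arbitrarily small move of $y_i$ we have $x\in B_r(y_i)$, and this persists when $x$ moves slightly. So we need only consider the set $I$ of indices for which $y_i$ is a foot. Let $\nu_i\in T_xX$, $i\in I$, be the transported normals. They are the gradients of the distances from the points $p(y_i)$. If they are linearly independent, a small move of $x$ decreases all of these distances.

Otherwise they span a space of dimension one or two. Choose a subspace $W\subset T_xX$ of codimension two that is orthogonal to all of them. Let
$$U=\{(\langle z,\nu_i\rangle)_{i\in I}:z\in T_xX\}\subset\RR^I.$$
The forms $q_{y_i}$ define a quadratic map $W\to\RR^I/U$, whose target has dimension at most two. By a theorem of Dines \cite{Dines}, the image of a real vector space under a pair of quadratic forms is a convex cone. So the image of our map contains the sum of its values on an orthonormal basis of $W$. That is, there are $w\in W$ and $z\in T_xX$ with
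$$q_{y_i}(w)+\langle z,\nu_i\rangle=\tr_Wq_{y_i}\qquad\text{for all }i\in I.$$
The right side is negative by Lemma \ref{lem:foot}(1). Moving $x$ and the $y_i$ as in Lemma \ref{lem:foot}(2) makes all the distances less than $r$.
\end{proof}

\begin{lemma}\label{lem:pairs}
Let $\cG$ be an $r$-gluing, and suppose that $\dist(p(y_1),p(y_2))=2r$. Then the indicator function of $\cG$ is constant on the intersection of $D_r$ with some neighborhood of $(y_1,y_2)$.
\end{lemma}

\begin{proof}
Let $x$ be the midpoint of $p(y_1)$ and $p(y_2)$.

Suppose first that one of the two points, say $y_1$, is not a foot of $x$. Choose $y^*\in Z$ with $x\in B_r(y^*)$, so close to $y_1$ that $(y^*,y_1)\in\cG$. Then $(y^*,y_2)\in D_r$. Let $(y_1',y_2')\in D_r$ be close enough to $(y_1,y_2)$. We have $(y^*,y_1')\in\cG$, and the midpoint of $p(y_1')$ and $p(y_2')$ lies in $B_r(y^*)\cap B_r(y_1')\cap B_r(y_2')$. By $(*)$, and because $\cG$ is open and closed in $D_r$,
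$$(y_1',y_2')\in\cG\iff(y^*,y_2')\in\cG\iff(y^*,y_2)\in\cG.$$
The last condition does not involve $(y_1',y_2')$.

Now suppose that both points are feet. We show that $D_r$ meets some neighborhood of $(y_1,y_2)$ in a connected set. Near this pair, $Z\times Z$ is the product of $\partial Z\times\partial Z$ with two inward collar coordinates. The smooth function $\ell(y,y')=\dist(p(y),p(y'))$ is increasing in both collar coordinates. So it suffices to treat $\{\ell<2r\}$ inside $\partial Z\times\partial Z$, where $(y_1,y_2)$ is a critical point of $\ell$.

By Lemma \ref{lem:foot}(2) and the triangle inequality, the Hessian of $\ell$ on the vector $(w,w)$ is at most $q_{y_1}(w)+q_{y_2}(w)$. This form has negative trace on every hyperplane, so it has at least two negative eigenvalues. The Morse lemma with parameters gives local coordinates $(u,v)$, with $u\in\RR^2$, in which
$$\ell=2r-|u|^2+g(v),\qquad g(0)=0.$$
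Take a neighborhood $\{|u|\le\epsilon\}\times V$, where $V$ is a ball on which $g<\epsilon^2$. Every point of $\{\ell<2r\}$ in it can be moved radially in $u$, within $\{\ell<2r\}$, to the set $\{|u|=\epsilon\}\times V$. This set is connected and lies in $\{\ell<2r\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:thicken}]
The union of a chain of gluings, ordered by extension, is a gluing. By Zorn's lemma it suffices to show that an $r$-gluing $\cG$ with $1\le r<r_c$ extends to a slightly larger radius.

The set $D^+$ of pairs with $\dist(p(y),p(y'))\le2r$ is compact modulo $\Gamma$. By Lemma \ref{lem:triples} with $y_3=y_2$, the set $D_r$ is dense in $D^+$. By Lemma \ref{lem:pairs}, the closures of $\cG$ and of $D_r\setminus\cG$ are disjoint. They therefore partition $D^+$, and they have disjoint, symmetric, $\Gamma$-invariant open neighborhoods $U$ and $U'$ in $Z\times Z$. For small $\epsilon>0$ we have $D_{r+\epsilon}\subset U\cup U'$ by compactness. Then $\cG_\epsilon=U\cap D_{r+\epsilon}$ is open and closed in $D_{r+\epsilon}$, and it meets $D_r$ in $\cG$.

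Suppose that $(*)$ fails for $\cG_\epsilon$ along a sequence $\epsilon\to0$. Modulo $\Gamma$, a subsequence of the offending triples converges to a triple $(y_1,y_2,y_3)$ whose closed balls of radius $r$ have a common point. Its pairs lie in $D^+$, so $(y_1,y_2),(y_2,y_3)\in U$ and $(y_1,y_3)\in U'$. These are open conditions. Lemma \ref{lem:triples} gives a nearby triple that satisfies them and whose open balls of radius $r$ have a common point. This contradicts $(*)$ for $\cG$.
\end{proof}

\section{Capping off and the proof of geometric stability}\label{sec:cap}

\begin{theorem}\label{thm:cap}
Let $2<c\le c_0$. Let $Z\subset Y$ be invariant compact sets in a partial cover, with $\dep>1$ on $Y$. Assume that $Z$ is a smooth domain with $H<-c$, and that $Y$ is reduced and minimizes $E_c$ among sets between $Z$ and $Y$. Then $N_1(Y)$ embeds in a finite cover $Q$ with
$$c\Vol(Q\setminus Y)\le\Per(Y).$$
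\end{theorem}

\begin{proof}
We construct partial covers $P^{(k)}$ and sets $Y_k\subset P^{(k)}$ that satisfy the same hypotheses, with the same $Z$, starting from $Y_0=Y$.

The set $Y_k$ is $c$-concave. At points of $Z$ this holds because $Z$ is $c$-concave, and at the other points it holds by Lemma \ref{lem:barrier}(1). By Theorem \ref{thm:thicken}, $N_1(Y_k)$ embeds in a partial cover $P^{(k+1)}$ in which $\dep\ge r_c$ on $Y_k$. Put $\eta=(r_c-1)/2$, and let $O$ be the closed $\eta$-neighborhood of $Y_k$ in $P^{(k+1)}$. It is compact, its boundary has measure zero, and $\dep>1$ on it.

Let $Y_{k+1}$ be the largest minimizer of $E_c$ among sets between $Z$ and $O$. It satisfies the hypotheses of the theorem. Since $E_c(Y_k\cap Y_{k+1})\ge E_c(Y_k)$, inequality \eqref{eq:submodular} shows that $Y_k\cup Y_{k+1}$ is also a minimizer. Hence $Y_k\subset Y_{k+1}$.

Write $v_k=\Vol(Y_{k+1}\setminus Y_k)$. Comparison with $Y_k$ gives
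$$\Per(Y_{k+1})+cv_k\le\Per(Y_k),$$
so that $c\sum_kv_k\le\Per(Y)$. On the other hand $d_O\ge\eta$ on $Y_k$. Lemma \ref{lem:barrier}(2) and Proposition \ref{prop:perimeter} therefore give
$$\Per(Y_{k+1})\le C_\eta v_k.$$
It follows that $\Per(Y_k)\to0$.

Let $Q$ be the union of the increasing sequence of partial covers $N_1(Y_k)$, and let $Y_\infty=\bigcup_kY_k\subset Q$. By lower semicontinuity, $Y_\infty$ has zero perimeter in $Q$. Up to a null set it is thus a union of components of $Q$. Every component of $Q$ meets some $Y_k$, and it does so in positive volume because $Y_k$ is reduced. So $Y_\infty$ has full measure in $Q$, which gives the volume bound.

The points of $Y_\infty$ are dense in $Q$ and have depth at least $1$ there. Hence all points of $Q$ have depth at least $1$, and $Q$ is complete. A local isometry from a complete manifold to $M$ is a covering map. Its degree is finite because $\Vol(Q)<\infty$.
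\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cap intro}]
By compactness, $H<-c$ on $\partial Z$ for some $c\in(2,c_0]$. Apply Theorem \ref{thm:cap} with $\Gamma_0=\Gamma$ and $Y=Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:geometric}]
The sets $Z\subset Y$ of Theorem \ref{thm:cut} satisfy the hypotheses of Theorem \ref{thm:cap}. For the resulting finite cover $Q$,
$$\Vol(P\setminus Y)+\Vol(Q\setminus Y)\le\Vol(P\setminus Y)+\Per(Y)\le C\Vol(P\setminus P_R).\qedhere$$
\end{proof}

By Proposition \ref{prop:algebraic}, this proves Theorem \ref{thm:main}.

\appendix
\section{Curvature and smoothing}\label{sec:appendix}

\subsection*{Proof of Proposition \ref{prop:curvature}}
It is convenient to rescale the metric so that the Ricci curvature is $-\kappa$, with $\kappa$ specified below. We shall find a tangent field $\beta$ with $|\beta|\le C|S|$, a constant $a>0$, and a continuous function $f$ depending only on $X$, such that
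\begin{equation}\label{eq:goal}
|S|^2-a\Div\beta\ge f(H),\qquad f(H)>\kappa\ \text{ whenever }H^2\le4\kappa.
\end{equation}
The proposition then follows by continuity of $f$ and scaling.

The manifold carries a parallel bundle of skew-symmetric endomorphisms. Locally this bundle has a frame $(J_a)$ of mutually orthogonal, isometric almost complex structures. It has rank $3$ in the quaternion-K\"ahler case and rank $36$ in the octonionic case. Let $\xi_a=J_a\nu$, and let $\phi_a$ be the tangential part of $J_a$ along the hypersurface. The field
$$\beta=\sum_a\phi_aS\xi_a$$
does not depend on the frame. At a given point we may assume that $\nabla J_a=0$. There, for tangent vectors $u$ and $v$,
$$\nabla_u\xi_a=\phi_aSu,\qquad(\nabla_u\phi_a)v=\langle v,\xi_a\rangle Su-\langle Su,v\rangle\xi_a.$$
Let $(e_i)$ be an orthonormal basis of the tangent space of the hypersurface. Since $\phi_a$ is skew, the Codazzi equation $(\nabla_uS)v-(\nabla_vS)u=\Rm(u,v)\nu$ gives
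$$\sum_i\langle\phi_a(\nabla_{e_i}S)\xi_a,e_i\rangle=-\frac12\sum_i\langle\Rm(e_i,\phi_ae_i)\nu,\xi_a\rangle.$$
Extend $S$ by $S\nu=0$. The product rule now yields
\begin{equation}\label{eq:divergence}
\Div\beta=\sum_a\Big(H\langle S\xi_a,\xi_a\rangle-|S\xi_a|^2+\tr(J_aSJ_aS)\Big)-\tau,
\end{equation}
where $\tau=\frac12\sum_{a,i}\langle\Rm(e_i,\phi_ae_i)\nu,\xi_a\rangle$ depends only on $\nu$.

\medskip
\emph{The quaternion-K\"ahler case.} Write $d=4k+4$ with $k\ge2$, and take $\kappa=4k+12$. By Alekseevsky's decomposition (see \cite[\S3]{Salamon}), $\Rm=\Rm_0+\mathsf W$. Here $\Rm_0$ is the curvature tensor of quaternionic hyperbolic space with sectional curvatures in $[-4,-1]$, and $\mathsf W$ is an algebraic curvature tensor such that every $\mathsf W(u,v)$ commutes with $J_1,J_2,J_3$.

The quantity $\langle\Rm_0(e,\phi_ae)\nu,\xi_a\rangle$ equals $2$ for a unit vector $e$ orthogonal to the quaternionic line of $\nu$, and it vanishes for $e=\xi_1,\xi_2,\xi_3$. So $\Rm_0$ contributes $12k$ to $\tau$. The sum of $\mathsf W(e,J_ae)$ over an orthonormal basis of the ambient tangent space is zero. So $\mathsf W$ contributes $-\sum_a\langle\mathsf W(\nu,\xi_a)\nu,\xi_a\rangle$. As $\mathsf W$ commutes with the $J_a$, this equals the cyclic sum of $\langle\mathsf W(\nu,\xi_1)\xi_2,\xi_3\rangle$, which vanishes by the Bianchi identity. Thus $\tau=12k$.

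Let $\bar S=\frac14(S+\sum_aJ_a^{-1}SJ_a)$ be the orthogonal projection of $S$ to the quaternion-linear endomorphisms. Then $\sum_a\tr(J_aSJ_aS)=|S|^2-4|\bar S|^2$. Put $m=\sum_a\langle S\xi_a,\xi_a\rangle$. The trace of $\bar S$ is $m$ on the quaternionic line of $\nu$, and $H-m$ on its orthogonal complement. Hence
$$4|\bar S|^2\ge m^2+\frac{(H-m)^2}{k},\qquad\sum_a|S\xi_a|^2\ge\frac{m^2}3.$$
Substituting in \eqref{eq:divergence} and minimizing over $m$,
$$|S|^2-\Div\beta\ge12k+\frac{(H-m)^2}k+\frac43m^2-Hm\ge12k-\frac{3k-4}{4(4k+3)}H^2.$$
When $H^2\le4\kappa$, the right side exceeds $\kappa$ by at least
$$8k-12-\frac{(3k-4)(4k+12)}{4k+3}=\frac{4(5k^2-11k+3)}{4k+3}.$$
This is positive for $k\ge2$, which proves \eqref{eq:goal}.

\medskip
\emph{The octonionic case.} Take sectional curvatures in $[-4,-1]$, so that $\kappa=36$. There is a parallel bundle spanned locally by nine anticommuting symmetric involutions $I_0,\dots,I_8$, and the $J_a$ are the products $I_iI_j$ with $i<j$; see \cite{Friedrich}. Since $\mathrm{Spin}(9)$ is transitive on the unit sphere, we may assume that $I_0\nu=\nu$. Then $\nu^\perp=V_+\oplus V_-$, where $I_0=\pm1$ on $V_\pm$. These spaces have dimensions $7$ and $8$, and they are irreducible under the stabilizer $\mathrm{Spin}(7)$ of $\nu$. Let $m$ be the trace of $S$ on $V_+$.

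The eight vectors $I_0I_j\nu$ form an orthonormal basis of $V_-$. The other $28$ vectors $\xi_a$ are unit vectors in $V_+$. By irreducibility, $\sum_a\xi_a\otimes\xi_a$ equals $4$ on $V_+$ and $1$ on $V_-$. Therefore
$$\sum_a\langle S\xi_a,\xi_a\rangle=H+3m,\qquad\sum_a|S\xi_a|^2\ge|S|^2+\frac37m^2.$$
The identity, the $I_i$, and the products of four distinct $I_i$ form an orthogonal basis of the $136$-dimensional space of symmetric endomorphisms. On these three families the operator $S\mapsto\sum_aJ_a^{-1}SJ_a$ acts by $36$, $20$ and $-4$ respectively. Since $\tr(I_0S)=2m-H$, we get
$$\sum_a\tr(J_aSJ_aS)\le4|S|^2-\frac{40}{16}H^2-\frac{24}{16}(2m-H)^2.$$
So \eqref{eq:divergence} gives
$$\Div\beta\le3|S|^2-3H^2+9Hm-\frac{45}7m^2-\tau.$$
By isotropy $\tau$ is a constant, and we may compute it on a horosphere. There $S=2$ on $V_+$ and $S=1$ on $V_-$, all the inequalities above are equalities, and $\beta=0$ by $\mathrm{Spin}(7)$-invariance. Substituting $|S|^2=36$, $H=22$ and $m=14$ gives $\tau=168$. Hence on every hypersurface
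$$|S|^2-\frac13\Div\beta\ge56+H^2-3Hm+\frac{15}7m^2\ge56-\frac{H^2}{20}.$$
This exceeds $36$ when $H^2\le144$, which proves \eqref{eq:goal}.\qed

\subsection*{Proof of Lemma \ref{lem:smoothing}}
We return to Ricci curvature $-1$. Let $\varrho=\dist(\cdot,Y)$. Choose $\epsilon>0$ so small that $\{\varrho\le3\epsilon\}$ is a compact subset of the given neighborhood and $c''=c-3\epsilon>c'$. On the collar $\{\epsilon/2<\varrho<3\epsilon\}$ the function $\varrho$ is semiconcave, say $\Hess\varrho\le A_0$ with $A_0>0$. At almost every point $x$ of the collar it is twice differentiable and $\Hess\varrho(\nabla\varrho,\cdot)=0$.

We claim that $\Delta\varrho(x)\le-c''$ at such a point. Let $y\in Y$ be nearest to $x$. Let $\nu$ be the direction of a shortest geodesic from $y$ to $x$, and let $\Pi$ be parallel transport along it. Near $y$ put $\Theta=\exp_x\circ\,\Pi\circ\exp_y^{-1}$, and let $\ell(z)$ be the length of the nearby geodesic from $z$ to $\Theta(z)$. The variation formulas give $d\ell(y)=0$ and $\tr_{\nu^\perp}\Hess\ell(y)\le\varrho(x)$. If a smooth function $\psi$ touches $\varrho$ from below at $x$, then $\psi\circ\Theta-\ell$ has a local maximum on $Y$ at $y$, with gradient $\nu$. By concavity,
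$$\tr_{\nu^\perp}\Hess\psi(x)\le-c+\varrho(x)\le -c''.$$
We may take $\Hess\psi(x)$ arbitrarily close to $\Hess\varrho(x)$, so the claim follows.

Consequently, if the normal of a hyperplane $W$ makes an angle $\vartheta$ with $\nabla\varrho$, then
$$\tr_W\Hess\varrho\le-c''\cos^2\vartheta+dA_0\sin^2\vartheta.$$
Put $A=dA_0+c''$ and $g=-e^{-A\varrho}$. Then $\Hess g=|\nabla g|(\Hess\varrho-A\,d\varrho\otimes d\varrho)$, so $\tr_W\Hess g\le-c''|\nabla g|$ for every $W$. Thus
$$\mathcal L(g)=\max_W\tr_W\Hess g+c'|\nabla g|$$
is bounded above by a negative constant almost everywhere on the collar. The singular part of the distributional Hessian of $g$ is negative semidefinite.

The operator $\mathcal L$ is convex in $g$, monotone in the Hessian, and invariant under isometries. On a small ball, identified with a ball in $X$, average the translates of $g$ against a smooth density concentrated near the identity of $G$. This gives smooth uniform approximations of $g$ on that ball with $\mathcal L<0$. Patch finitely many of them by a regularized minimum, as in Richberg's method \cite{Richberg}, and then average over $\Phi$. By convexity and monotonicity, both operations preserve the condition $\mathcal L<0$. We obtain a smooth invariant function $\tilde g$ on a neighborhood of $\{\epsilon\le\varrho\le2\epsilon\}$, as close to $g$ as we wish, with $\mathcal L(\tilde g)<0$.

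Let $t$ be a regular value of $\tilde g$ close to $-e^{-3A\epsilon/2}$. Then
$$Z=\{\varrho\le\epsilon\}\cup\{\epsilon\le\varrho\le2\epsilon,\ \tilde g\le t\}$$
is an invariant compact smooth domain containing $Y$. Its boundary has mean curvature $\tr_{\nu^\perp}\Hess\tilde g/|\nabla\tilde g|<-c'$.\qed

\end{document}
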